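\documentclass[letterpaper,reqno,11pt]{article}
\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{graphsAgain}{Theorem \ref{th:graphs}}
\newtheorem*{curvesAgain}{Theorem \ref{th:curves}}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\pts}{\mathcal P}
\newcommand{\curves}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ee}{\mathbf{e}}

\begin{document}
\title{Point-curve incidences in the complex plane without a degree bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We obtain incidence bounds in $\CC^2$ whose constants do not depend on the degrees of the curves. For any $m$ points and any $D$, only $O_\eps(1)$ polynomials of degree at most $D$ have graphs through $D+\eps m$ of the points. This threshold is optimal. The classical argument needs about $\sqrt{Dm}$ points, and recent work reaches the optimal threshold with the bound $m^{O(1)}$. It follows that every Reed--Solomon code in characteristic zero achieves list-decoding and list-recovery capacity with lists of constant size. For arbitrary irreducible curves, we improve the leading term of the B\'ezout incidence bound by any constant factor, uniformly in the degrees. The proofs lift the curves to solutions of one differential equation, pass a surface through many of the lifts, and apply the Bogomolov--Sommese vanishing theorem.
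\end{abstract}

\section{Introduction}
Given a finite set of points $\pts$ and a finite set of curves $\curves$ in a plane, write $I(\pts,\curves)$ for the number of pairs $(p,\gamma)\in\pts\times\curves$ with $p\in\gamma$. Szemer\'edi and Trotter \cite{ST} found the largest possible order of this quantity for real lines. The extensions of their theorem to algebraic curves treat the degree as a constant. Here we ask what remains true when the degree grows with the number of points.

This question is also central in coding theory. Counting the graphs of polynomials of degree at most $D$ that pass through many of $m$ given points is the list-decoding problem for Reed--Solomon codes, and there $D$ is usually proportional to $m$.

\subsection{Previous work}
Pach and Sharir \cite{PS} bounded the incidences between points and real curves. Our starting point is the complex version of their theorem.

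\begin{theorem}[Sheffer, Szab\'o, and Zahl \cite{SSZ}]\label{th:SSZ}
Consider a set $\pts$ of $m$ points and a set $\curves$ of $n$ algebraic curves of degree at most $D$ in $\CC^2$. Assume that no $k$ of the points lie on more than $s$ of the curves, and that no two of the curves share more than $s$ of the points. Then
\[
I(\pts,\curves)=O_{\eps,D,k,s}\big(m^{\frac{k}{2k-1}+\eps}n^{\frac{2k-2}{2k-1}}+m+n\big).
\]
\end{theorem}

Better exponents are known over the reals \cite{SZ}. Lewko \cite{Lewko} recently proved the Szemer\'edi--Trotter theorem over arbitrary fields, and Makhul and Warren \cite{MW} deduced bounds for curves. All of these bounds deteriorate with the degree. For example, general curves of degree $D$ force $k$ to be of order $D^2$ in Theorem \ref{th:SSZ}. The standard estimate that is uniform in the degree comes from the theorems of B\'ezout and Cauchy--Schwarz. For distinct irreducible curves it reads
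\begin{equation}\label{eq:bezout}
I(\pts,\curves)\le \sqrt m\sum_{\gamma\in\curves}\deg\gamma+m.
\end{equation}

For graphs of polynomials of degree at most $D$, the same argument is called the Johnson bound. It controls the graphs that contain at least $(1+\eps)\sqrt{Dm}$ points (see also \cite{GS}). Bounds of constant size are known down to $D+\eps m$ points when the $x$-coordinates are generic \cite{BGM}. For arbitrary $x$-coordinates, that threshold was first reached in 2026.

\begin{theorem}[Brakensiek, Chen, Putterman, Zhang, and Zheng \cite{BCPZZ}; in this form \cite{Jer,HKS}]\label{th:BCPZZ}
Fix $R,\eps>0$, and let $\pts\subset\FF_p^2$ consist of $m$ points with distinct $x$-coordinates, where $p$ is prime. Then $m^{O_{R,\eps}(1)}$ polynomials of degree less than $Rm$ have graphs containing at least $(R+\eps)m$ points of $\pts$.
\end{theorem}

It was conjectured that the number of such polynomials is bounded independently of $m$. Alrabiah, Goyal, and Guruswami \cite{AGG} refuted this for $m=p$.

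\subsection{New results}
We show that over the complex numbers the bound is indeed a constant, with no assumption on the points.

\begin{theorem}\label{th:graphs}
For every $\eps>0$ there is a number $L(\eps)$ with the following property. Let $\pts\subset\CC^2$ be a set of $m\ge1$ points and let $D\ge0$ be an integer. Then at most $L(\eps)$ polynomials of degree at most $D$ have graphs containing at least $D+\eps m$ points of $\pts$.
\end{theorem}

The threshold cannot be lowered to $D+o(m)$. Among $m_0$ generic points, every $D_0+1$ lie on their own graph of degree $D_0$. Pulling back by $x\mapsto x^N$ gives $\binom{m_0}{D_0+1}$ graphs that contain $D+m/m_0$ points, for arbitrarily large $m$. In particular, $L(\eps)$ is at least exponential in $1/\eps$.

\begin{corollary}\label{co:RS}
Let $x_1,\ldots,x_n$ be distinct elements of a field of characteristic zero, and let $Y_1,\ldots,Y_n$ be subsets of the field of size at most $\ell$. At most $L(\eps/\ell)$ polynomials $f$ of degree at most $D$ satisfy $f(x_i)\in Y_i$ for at least $D+\eps n$ indices $i$. The same holds in every characteristic $p>p_0(n,\ell,\eps)$.
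\end{corollary}

This follows from Theorem \ref{th:graphs} by the Lefschetz principle. Some condition on the characteristic is necessary, since each of the $p$ polynomials $(x-c)^{(p-1)/2}$ passes through $p-1$ points of $\FF_p\times\{\pm1\}$.

The same method applies to arbitrary curves.

\begin{theorem}\label{th:curves}
For every $\eps>0$ there is a number $C_\eps$ such that every set $\pts\subset\CC^2$ of $m$ points and every finite set $\curves$ of irreducible algebraic curves satisfy
\[
I(\pts,\curves)\le\eps\sqrt m\sum_{\gamma\in\curves}\deg\gamma+C_\eps\Big(m+\sum_{\gamma\in\curves}(\deg\gamma)^2\Big).
\]
\end{theorem}

The last sum is needed, as a pencil of curves of degree $D$ through $D^2$ points shows. Our proofs give no explicit values for $L(\eps)$, $p_0$, or $C_\eps$. In particular, Theorem \ref{th:curves} is not a power saving over \eqref{eq:bezout}.

The key lemma of \cite{SSZ} regards complex curves as leaves of a foliation, and so do we. First, the interpolation method of \cite{BCPZZ} shows that all of the curves solve one differential equation. Counting the solutions of this equation is what costs a power of $m$ in Theorem \ref{th:BCPZZ}. Instead, we pass a surface through many of the solutions. The form $dy-y'dx$ vanishes along these solutions and over $\pts$, and the Bogomolov--Sommese theorem then forces it to have many poles (Proposition \ref{pr:key}). Finally, we show that it has few poles (Sections \ref{sec:graphs} and \ref{sec:curves}).

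The use of differential equations to bound curves on a surface goes back to Bogomolov \cite{Bog} and to Green and Griffiths \cite{GG}. Our theorems resemble uniform cases of Vojta's conjecture over function fields. Guo, Hou, and Xie \cite{GHX} recently proved the Green--Griffiths--Lang conjecture for surfaces, citing work of OpenAI on Vojta's conjecture. We use neither work, and we have not determined whether they give another route to our results.

\section{Preliminaries}
\subsection{Divisors on surfaces}
All varieties are complex. Recall that on a smooth projective surface, a $\mathbb Q$-divisor $B$ is big if $B^2>0$ and $B\cdot H>0$ for some nef divisor $H$. We rely on two further results.

\begin{theorem}[Bogomolov--Sommese; see {\cite[Corollary 6.9]{EV}}]\label{th:BS}
Let $S$ be a smooth projective surface, $\Delta$ a simple normal crossing divisor, and $M$ any divisor. If $\Omega^1_S(\log\Delta)\otimes\OO(-M)$ has a nonzero section, then $M$ is not big.
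\end{theorem}

\begin{theorem}[Seidenberg \cite{Sei}; Burns and Wahl \cite{BW}]\label{th:lift}
Every local vector field on an irreducible surface lifts to the minimal resolution of its normalization.
\end{theorem}

\begin{lemma}\label{le:smooth}
Let $\Gamma$ be a reduced curve on a smooth projective surface $S$, and let $\gamma$ be a component of $\Gamma$. Blow up singular points of $\Gamma$ until its strict transform $\Gamma'$ is smooth. Then the strict transform $\gamma'$ of $\gamma$ satisfies $\gamma'^2\ge-4-2K_S\cdot\gamma-\Gamma\cdot\gamma$.
\end{lemma}
\begin{proof}
Let $m_q$ and $M_q\ge2$ be the multiplicities of $\gamma$ and $\Gamma$ at the successive centers $q$. The components of $\Gamma'$ are disjoint, so $\gamma'^2=\Gamma'\cdot\gamma'\le\Gamma\cdot\gamma-2\sum m_q$. Adjunction gives $\gamma'^2\ge-2-K_S\cdot\gamma-\sum m_q$. Eliminating $\sum m_q$ proves the lemma.
\end{proof}

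\subsection{Bad sequences and jets}
Fix $0<\eps<1$. A \emph{bad sequence} is a sequence of pairs $(\pts,\curves)$, with $m=|\pts|\to\infty$, of one of the following two types.
\begin{itemize}
\item[(A)] The curves are graphs of polynomials of degree at most $D$, where $D$ may vary along the sequence. Each contains at least $D+\eps m$ points of $\pts$, and $|\curves|\to\infty$.
\item[(B)] The curves are irreducible, have degree $o(\sqrt m)$, and are not vertical lines. Each $\gamma\in\curves$ contains at least $\eps\sqrt m\deg\gamma$ points of $\pts$, and $\sum\deg\gamma/\sqrt m\to\infty$.
\end{itemize}
We will show that bad sequences do not exist. Fix one, together with a non-principal ultrafilter on its index set. Limits are taken along the ultrafilter, and all statements are asserted for almost all indices. A \emph{constant} is a number that does not depend on the index. All estimates are uniform in $\gamma\in\curves$.

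We use variables $x,\,y=y_0,\,y_1,\,y_2,\ldots$ and the derivation $\partial=\partial_x+\sum_i y_{i+1}\partial_{y_i}$. A polynomial $G$ in these variables restricts to a rational function $G|_\gamma$ on each $\gamma\in\curves$, by setting $y_i=d^iy/dx^i$. The \emph{order} of $G$ is the largest $i$ such that $y_i$ occurs in $G$.

In case (A) the \emph{base variable} is $x$, and we set $a=m$ and $w(\gamma)=m$. In case (B) the base variables are $x,y$, and we set $a=\lceil\sqrt m\rceil$ and $w(\gamma)=a\deg\gamma$. The remaining variables are the \emph{fiber variables}. Extend the \emph{weight} $w$ additively to families of curves. In both cases $w(\curves)/m\to\infty$.

A \emph{bounded polynomial} is a sequence of polynomials of constant order, with degree $O(a)$ in the base variables and degree $O(1)$ in the fiber variables. Its \emph{density} is the limit of $w(\{\gamma:G|_\gamma=0\})/w(\curves)$. A nonzero bounded polynomial in $x,y$ alone vanishes on curves of total weight $O(m)$, so it has density zero.

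Choose a nonzero polynomial $\phi$ in the base variables that vanishes on $\pts$ and has degree at most $2a$. We delete the curves on which $\phi$ vanishes.

In case (B), let $F$ be the equation of $\gamma$. By induction, $y_i=R_i/F_y^{2i-1}$ on $\gamma$ for $i\ge1$, where $\deg R_i\le(2i-1)\deg\gamma$. Thus, for constant $i\ge1$, the function $y_i$ has $O((\deg\gamma)^2)=o(w(\gamma))$ poles on the smooth projective model of $\gamma$. Call a point of $\gamma$ \emph{regular} if $F_y\neq0$ there. By B\'ezout's theorem, $\gamma$ has at least $(\eps-o(1))w(\gamma)$ regular points in $\pts$. In case (A) every point is regular.

\section{Lifting the curves to a variety of jets}\label{sec:ode}
This section produces a variety of constant dimension in which the lifts of our curves behave like generic curves. The first lemma is the interpolation argument of \cite{BCPZZ} (see also \cite{Jer,HKS}), adapted to cover both cases.

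\begin{lemma}\label{le:ode}
Some nonzero bounded polynomial vanishes on every curve of $\curves$.
\end{lemma}
\begin{proof}
Set $\beta=\eps/4$. We will take a large constant $k$ and then a much larger constant $\mu$. For $e\in\mathbb Z_{\ge0}^k$ write $|e|=\sum e_i$ and $\|e\|=\sum ie_i$. The number $N(R)$ of vectors with $\|e\|\le R$ is asymptotic to $R^k/(k!)^2$. Put
\[
h=\sum_{i\le k}1/i,\qquad R=(1+\beta/2)\mu(k+1)/h.
\]
Computing the centroid of the simplex shows that the average of $|e|$ over these vectors is asymptotic to $(1+\beta/2)\mu$ as $\mu\to\infty$. By Markov's inequality, at least $\beta N(R)/3$ of them satisfy $|e|\le(1+\beta)\mu$.

Let $G$ be a linear combination of the monomials $x^uy^vy_1^{e_1}\cdots y_k^{e_k}$ with $\|e\|\le R$ and $|e|\le(1+\beta)\mu$. In case (A) we require $u\le\beta\mu m$ and $v\le\beta\mu$. In case (B) we require $u,v\le\beta\mu\sqrt m$. There are at least $\beta^3\mu^2mN(R)/3$ coefficients.

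For each $p=(x_p,y_p)\in\pts$, we ask that $G$ become divisible by $t^\mu$ after the substitution
\[
x=x_p+t,\qquad y=y_p-\sum_{i=1}^k\frac{(-t)^i}{i!}y_i+t^{k+1}z.
\]
By Taylor's formula, $G|_\gamma$ then vanishes to order $\mu$ at $p$ whenever $p$ is a regular point of $\gamma$. A monomial $t^uz^cy_1^{e_1}\cdots y_k^{e_k}$ in the substituted polynomial has $c\le u/k$ and $\|e\|\le R+u$. So $p$ imposes at most $\mu(\mu/k+1)N(R+\mu)$ linear conditions. As $\mu\to\infty$,
\[
N(R+\mu)/N(R)\to(1+\mu/R)^k\le\exp\big(h/(1+\beta/2)\big),
\]
and the right side is $o(k)$ as $k\to\infty$. Hence, for suitable $k$ and $\mu$, there is a nonzero solution $G$.

In case (A), $G|_\gamma$ is a polynomial of degree at most $\mu(D+3\beta m)$ with at least $\mu(D+\eps m)$ zeros. In case (B), it has at most $(2\beta\mu+o(1))w(\gamma)$ poles and at least $(\eps\mu-o(1))w(\gamma)$ zeros. In both cases $G|_\gamma=0$.
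\end{proof}

Among the nonzero bounded polynomials of positive density, choose $Q$ with the smallest order $d$, and then with the smallest degree in $y_d$. Note that $d\ge1$. Only $O(1)$ irreducible factors of $Q$ involve $y_d$, and the product of the other factors has density zero. So we may assume that $Q$ is irreducible. By minimality, $\sigma=\partial Q/\partial y_d$ has density zero. We keep only the curves on which $Q$ vanishes and $\sigma$ does not. What remains is again a bad sequence.

For a constant $k\ge d$, define
\[
V_k^\circ=\{Q=\partial Q=\cdots=\partial^{k-d}Q=0,\ \sigma\neq0\}\subset\CC^{k+2},
\]
and let $V_k$ be its closure. For $i\ge1$, the polynomial $\partial^iQ$ is $\sigma y_{d+i}$ plus terms of lower order. Thus $V_k^\circ$ is smooth and irreducible of dimension $d+1$, its equations have independent differentials, and $x,y_0,\ldots,y_{d-1}$ are local coordinates on it. Each $\gamma\in\curves$ lifts to a curve in $V_k$ that meets $V_k^\circ$. We denote the lift by $\gamma$ as well.

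By the Picard--Lindel\"of theorem, every point of $V_{k+1}^\circ$ is the jet of a local solution of $Q=0$. Therefore, if a polynomial $G$ vanishes on $V_k$, then $\partial G$ vanishes on $V_{k+1}$.

\begin{lemma}\label{le:generic}
A bounded polynomial $G$ of order at most $k$ that does not vanish on $V_k$ has density zero.
\end{lemma}
\begin{proof}
Multiply $G$ by a power of $\sigma$ and eliminate $y_{d+1},\ldots,y_k$ using the equations of $V_k$. Then multiply by a power of the leading coefficient of $Q$ in $y_d$, and take the remainder modulo $Q$. The result is a bounded polynomial $G'$ of order at most $d$ whose degree in $y_d$ is smaller than that of $Q$. Neither multiplier vanishes on $V_k$, so $G'\neq0$. By minimality, $G'$ has density zero. It vanishes on every curve on which $G$ vanishes.
\end{proof}

The conclusion is automatically uniform over all polynomials that satisfy fixed degree bounds, since we may apply it to the worst such polynomial at each index.

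\section{Surfaces through many lifted curves}
Fix constants $k\ge d$ and $\lambda\in\mathbb Z_{\ge1}$, with $\lambda=1$ in case (A). Compactify $\CC^{k+2}$ as a product of two projective spaces, one for the base variables and one for the fiber variables. Let $H$ and $T$ be the corresponding hyperplanes at infinity, let $\overline V$ be the closure of $V_k$, and set
\[
A=aH+\lambda T,\qquad \delta=A^{d+1}\cdot\overline V.
\]
We say that a polynomial has \emph{level} $j$ if it is a section of $jA$. That is, its degree is at most $ja$ in the base variables and at most $j\lambda$ in the fiber variables. The equations of $V_k$ have level $O(1)$, so $\delta=O(m)$ by B\'ezout's theorem. Every lifted curve satisfies $aH\cdot\gamma=w(\gamma)$. Moreover, $T\cdot\gamma\le D$ in case (A) and $T\cdot\gamma=o(w(\gamma))$ in case (B). Thus $A\cdot\gamma\le2w(\gamma)$.

Let $S\subset\overline V$ be an irreducible surface that dominates the $(x,y)$-plane, with degree $\deg(S/\CC^2)$. On a resolution of $S$, let $U$ be the smallest effective divisor that bounds the poles of both $y$ and $y_1$. It moves without fixed components, so it is nef. We have $U\le T$ in case (A) and $U\le H+T$ in case (B). The number
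\[
\Lambda(S)=m\deg(S/\CC^2)+aH\cdot(U+H)
\]
does not depend on the resolution. The aim of this section is the following lower bound. It is essential that $c$ does not depend on $k$ or $\lambda$.

\begin{proposition}\label{pr:key}
There is $c=c(d,\eps)>0$ such that, for all $k$ and $\lambda$ as above, the following holds for some constant $j$. There are irreducible surfaces $S_1,\ldots,S_n\subset\overline V$, each dominating the plane and containing a lifted curve, such that
\begin{equation}\label{eq:upper}
N_1\cdot N_2\cdot\sum_iS_i\le(2j)^{d-1}N_1\cdot N_2\cdot A^{d-1}\cdot\overline V\qquad\text{for }N_1,N_2\in\{H,T,A\},
\end{equation}
and
\begin{equation}\label{eq:lower}
\sum_i\Lambda(S_i)\ge c\,(2j)^{d-1}\delta.
\end{equation}
\end{proposition}

We first select many curves that can be separated from each other. The proof combines a lower bound for the Hilbert function, of the kind proved in \cite{CP}, with random sampling as in \cite{GK}.

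\begin{lemma}\label{le:separate}
Let $j$ be a sufficiently large constant divisible by $d+2$. There is a family $\Gamma\subset\curves$ with
\[
w(\Gamma)\ge\frac{j^d\delta}{24(d+2)^{d+1}}
\]
such that, for each $\gamma\in\Gamma$, some polynomial of level $j$ vanishes on $\Gamma\setminus\{\gamma\}$ but not on $\gamma$.
\end{lemma}
\begin{proof}
Let $j'=j/(d+2)$. By Bertini's theorem, $d+1$ generic polynomials of level $j'$ meet $V_k^\circ$ transversally in $h=j'^{\,d+1}\delta$ points. Together with the equations of $V_k$, they form a list $F_1,\ldots,F_{k+2}$. Let $z$ be one of the $h$ points. Write $F_i(u)=\sum_lg_{il}(u)(u_l-z_l)$, where $g_{il}$ has the same level as $F_i$. Then $\det(g_{il})$ is nonzero at $z$ and vanishes at the other $h-1$ points. Its level is $(d+1)j'+O(1)\le j$. So the polynomials of level $j$ span a space of dimension at least $h$ on $V_k$.

For $\Gamma_0\subset\curves$, let $\operatorname{cl}(\Gamma_0)$ be the set of curves on which every polynomial of level $j$ that vanishes on $\Gamma_0$ also vanishes. Vanishing on $\gamma$ imposes at most $jA\cdot\gamma+1\le3jw(\gamma)$ conditions. If $w(\Gamma_0)<h/(3j)$, then some polynomial of level $j$ vanishes on $\Gamma_0$ but not on $V_k$. In that case Lemma \ref{le:generic} gives $w(\operatorname{cl}(\Gamma_0))\le w(\curves)/2$.

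Now put each curve in $\Gamma_0$ independently with probability $\rho=h/(6jw(\curves))$, which is less than $1$ because $h=O(m)$. By Markov's inequality, $w(\Gamma_0)<h/(3j)$ with probability at least $1/2$. Let $\Gamma$ consist of the $\gamma\in\Gamma_0$ with $\gamma\notin\operatorname{cl}(\Gamma_0\setminus\{\gamma\})$. Then $\Pr(\gamma\in\Gamma)\ge\rho\Pr(\gamma\notin\operatorname{cl}(\Gamma_0))$, so $\EE\,w(\Gamma)\ge\rho\,w(\curves)/4=h/(24j)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:key}]
Take $j$ large and $\Gamma$ as in Lemma \ref{le:separate}, and fix a general point $z_\gamma$ on each $\gamma\in\Gamma$.

\paragraph{Constructing the surfaces.}
Near $z_\gamma$, the curve $\gamma$ is cut out transversally by polynomials of level $1$. These are $y_i-f^{(i)}(x)$ in case (A), where $\gamma$ is the graph of $f$. In case (B) they are $F$ and $F_y^{2i-1}y_i-R_i$. Multiplying them by the separating polynomial of $\gamma$, we see that the polynomials of level $2j$ that vanish on $\Gamma$ span the conormal space of $\gamma$ at $z_\gamma$. Choose $d$ generic such polynomials $G_1,\ldots,G_d$. At every $z_\gamma$, their differentials form a basis of the conormal space of $\gamma$ in $V_k$, and $x,y,G_1,\ldots,G_{d-1}$ are local coordinates on $V_k$.

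Let $S_1,\ldots,S_n$ be the components of $\overline V\cap\{G_1=\cdots=G_{d-1}=0\}$ that contain curves of $\Gamma$. They are surfaces that dominate the plane, and each $\gamma\in\Gamma$ lies on exactly one of them. Intersecting with the $G_i$ one at a time, and keeping only components through the points $z_\gamma$, gives \eqref{eq:upper}.

Let $S$ be one of these surfaces, and let $\Gamma_S$ be the set of curves of $\Gamma$ that lie on it. We will prove that
\begin{equation}\label{eq:one}
w(\Gamma_S)\le480\,dj\,\eps^{-2}\Lambda(S).
\end{equation}
Summing \eqref{eq:one} over the surfaces and using Lemma \ref{le:separate} gives \eqref{eq:lower}. We also write $\Gamma_S$ for the sum of these curves, and we keep the same names for strict transforms.

\paragraph{Self-intersections.}
Let $F_1,\ldots,F_k$ be the equations of $V_k$ followed by $G_1,\ldots,G_{d-1}$. The Jacobian determinants
\[
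\xi_1(g)=\operatorname{Jac}(g,y,F_1,\ldots,F_k),\qquad\xi_2(g)=\operatorname{Jac}(x,g,F_1,\ldots,F_k)
\]
define vector fields that are tangent to $S$ and independent at each $z_\gamma$. Their coefficients have level $2(d-1)j+O(1)\le2dj$. By Theorem \ref{th:lift}, they lift to vector fields twisted by $2djA$ on a resolution of $S$. Their wedge product is a section of $-K+4djA$ that does not vanish identically on any $\gamma$. Hence $K\cdot\gamma\le8djw(\gamma)$. Since $G_d$ vanishes to order exactly one along each component of $\Gamma_S$, we also have $\Gamma_S\cdot\gamma\le2jA\cdot\gamma\le4jw(\gamma)$.

Blow up as in Lemma \ref{le:smooth} to make $\Gamma_S$ smooth. Next, blow up base points until $x$ and $y$ are morphisms to $\PP^1$. Finally, blow up base points until the ideal of $\pts$ pulls back to the ideal of a divisor $E$. In the last two steps, every center on $\gamma$ lowers the degree on $\gamma$ of the relevant pencil or residual ideal by at least one. These degrees are initially at most $A\cdot\gamma\le 2w(\gamma)$ for each pencil, and at most $2w(\gamma)$ for the ideal, because it contains $\phi$. So at most $6w(\gamma)$ of these centers lie on $\gamma$. We now let $S$ denote the resulting smooth surface. On it, the curves of $\Gamma_S$ are smooth and disjoint, and
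\begin{equation}\label{eq:self}
\gamma^2\ge-30\,dj\,w(\gamma),\qquad E\cdot\gamma\ge|\gamma\cap\pts|,\qquad E^2=-m\deg(S/\CC^2).
\end{equation}

\paragraph{The contact form.}
Consider $\theta=dy-y_1dx$, which is nonzero on $S$ because $dx\wedge dy\neq0$. Choose a birational morphism $\pi\colon S'\to S$ from a smooth surface, and a simple normal crossing divisor $\Delta$ on $S'$. We require $\Delta$ to contain the preimage of $\Gamma_S$ and the zeros and poles of $x$, $y$, and all $x-x_p$ and $y-y_p$ with $p\in\pts$. Let $M$ be the largest divisor for which $\theta$ is a section of $\Omega^1_{S'}(\log\Delta)\otimes\OO(-M)$. By Theorem \ref{th:BS}, $M$ is not big.

Near the preimage of $p\in\pts$, write
\[
\theta=(y-y_p)\,d\log(y-y_p)-y_1(x-x_p)\,d\log(x-x_p).
\]
Elsewhere, write $\theta=y\,d\log y-y_1x\,d\log x$. These expressions show that $M\ge\pi^*(E-U-H)$.

On the other hand, $\theta$ is a section of $\Omega^1_S\otimes\OO(2U+2H)$, and it pulls back to zero on $\Gamma_S$. Take local coordinates $z,z'$ with $\Gamma_S=\{z=0\}$. After clearing its poles, $\theta$ has the form $z(g_1\,dz/z+g_2\,dz')$ with $g_1,g_2$ regular. Thus $M\ge\pi^*(\Gamma_S-2U-2H)$.

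Set $t=\eps/(60dj)$. A convex combination of the two inequalities shows that
\[
B=N+t\Gamma_S,\qquad\text{where }N=(1-t)E-(1+t)(U+H),
\]
is not big.

\paragraph{Intersection numbers.}
For each $\gamma\in\Gamma_S$ we have $N\cdot\gamma\ge\eps w(\gamma)/2$. In case (A) this holds because $N\cdot\gamma\ge(1-t)(D+\eps m)-(1+t)(D+1)$ and $D\le m$. In case (B) it holds because $(U+H)\cdot\gamma=o(w(\gamma))$.

The divisor $U+H$ is nef, and $E$ is contained in the divisor of the section $\phi$ of $2aH$. Hence
\[
N^2\ge E^2-4aH\cdot(U+H)\ge-4\Lambda(S).
\]
Together with \eqref{eq:self}, this gives
\[
B^2\ge\tfrac12t\eps\,w(\Gamma_S)-4\Lambda(S),\qquad aH\cdot B\ge t\,w(\Gamma_S)-2\Lambda(S).
\]
Since $B$ is not big, the two right sides cannot both be positive. This proves \eqref{eq:one}.
\end{proof}

\section{Proof of Theorem \ref{th:graphs}}\label{sec:graphs}
We recall the statement.
\begin{graphsAgain}
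For every $\eps>0$ there is a number $L(\eps)$ with the following property. Let $\pts\subset\CC^2$ be a set of $m\ge1$ points and let $D\ge0$ be an integer. Then at most $L(\eps)$ polynomials of degree at most $D$ have graphs containing at least $D+\eps m$ points of $\pts$.
\end{graphsAgain}

Each such graph is determined by the points that it contains, so there are at most $2^m$ of them. If the theorem fails, we therefore obtain a bad sequence of type (A). To contradict Proposition \ref{pr:key}, we show that $y$ and $y_1$ have far fewer poles than the higher derivatives. The main step is the following relation.

\begin{lemma}\label{le:relation}
Let $1/\eta$ be a positive integer. There are constants $k_0\ge d$ and $s\ge1$, and polynomials $g,g_1$ of order at most $k_0$ and degree at most $\eta s$ in the fiber variables, such that $y^sg=g_1$ on $V_{k_0}$ and $g$ has density zero.
\end{lemma}
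\begin{proof}
Put $M_0=6/\eta$. We take an integer $M\ge M_0$ that is large in terms of $\eps$ and $\eta$, then $k=k_0=2dM^3$, and then a much larger constant $J\ge k$.

\paragraph{Spaces of functions.}
Let $W(J,i)$ be the $\CC(x)$-span of the functions $y^{i'}G$ on $V_k$, where $0\le i'\le i$ and $G$ is a monomial of degree at most $J$ in $y_0,\ldots,y_k$. Fix a basis of monomials. Their values on the curves are polynomials in $x$ of degree $O(m)$. By Cramer's rule, if a nonzero element of $W(J,i)$ vanishes on a family of curves, then so does a nonzero element that is a bounded polynomial. By Lemma \ref{le:generic}, every nonzero element has density zero. In particular, we may view $W(J,i)$ as a subspace of $\CC(x)^{\curves}$.

The constants $n(J,i)=\dim W(J,i)$ form the Hilbert function of a standard bigraded algebra over the ultrapower of $\CC(x)$. So they agree with a polynomial when $J$ and $i$ are large \cite{vdW}. Since $y_0,\ldots,y_{d-1}$ is a transcendence basis, $n(J,i)$ is at least $\binom{J+d}{d}$ and is $O((J+i)^d)$. Also $n(J,i)\le(i+1)n(J,0)$. Hence, for large $J$ and $i$,
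\[
n(J,i)=P_0(J)+iP_1(J),\qquad P_0(J)=c_0J^d+\cdots,\qquad P_1(J)=c_1J^{d-1}+\cdots,
\]
where $P_0,P_1$ are polynomials, $c_0>0$, and $c_1\ge0$. Write $W_i=W(J,i)$, $n_i=n(J,i)$, and $e=P_1(J)$.

Suppose first that $c_1\le\eta c_0/4$, and let $s=2J/\eta$. Then $n_{J+s}<2n_J$, so the subspaces $W_J$ and $y^sW_J$ of $W_{J+s}$ share a nonzero element. After clearing denominators, this is the required relation.

It remains to rule out $c_1>\eta c_0/4$. In that case $e>0$, and for $J\le i\le MJ$ we have
\begin{equation}\label{eq:sizes}
n_J\le M_0Je,\qquad(i-J)e\le n_i\le2MJe,\qquad n(J+1,i)-n_i\le2dMe.
\end{equation}
All indices $i$ below lie in this range.

\paragraph{Vector bundles.}
For $\tau\in\mathbb Z^{\pts}$, let $\WW_i(\tau)$ be the subbundle of
\[
\bigoplus_{\gamma\in\curves}\OO_{\PP^1}\Big(-\sum_{p\in\gamma\cap\pts}\tau_p[x_p]\Big)
\]
whose generic fiber is $W_i$. Its degree is denoted by $D_i(\tau)$. Let $\ee_p\in\mathbb Z^\pts$ be the unit vectors and let $\one=\sum\ee_p$.

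Let $\curves_p$ be the set of curves through $p$. The fiber of $\WW_i(\tau)$ at $x_p$ is a subspace of $\CC^{\curves}$. Let $q_p^+(\tau)$ be the dimension of its projection to $\CC^{\curves_p}$, and let $q_p^-(\tau)$ be the dimension of its intersection with $\CC^{\curves_p}$. Then
\[
q_p^+(\tau)=D_i(\tau)-D_i(\tau+\ee_p),\qquad q_p^-(\tau)=D_i(\tau-\ee_p)-D_i(\tau)=q_p^+(\tau-\ee_p).
\]
For distinct points on one vertical line, the sets $\curves_p$ are disjoint. Hence the subsheaf $\WW'=\sum_p\WW_i(\tau-\ee_p)$ of $\WW_i(\tau-\one)$ has degree $D_i(\tau)+\sum_pq_p^-(\tau)$. Considering the projection of the fiber to the union of these sets, we also get
\begin{equation}\label{eq:qs}
\sum_pq_p^-(\tau)\le D_i(\tau-\one)-D_i(\tau)\le\sum_pq_p^+(\tau),\qquad D_i(\tau)-D_i(\tau+\one)\le\sum_pq_p^+(\tau).
\end{equation}

\paragraph{On average, $q_p^+$ is close to $q_p^-$.}
We claim that
\begin{equation}\label{eq:slow}
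q_p^+(\tau+k\ee_p)\le q_p^+(\tau)+2dMe.
\end{equation}
The argument resembles the estimates for matrices of low displacement rank in \cite{BT}. For $G\in\CC(x)^\curves$, measure the order of each coordinate at $x_p$ relative to the order prescribed by $\tau$. Let $v_1(G)$ be the smallest of these orders over $\curves_p$, and let $v_0(G)$ be the smallest over the other curves. By passing to fibers, we see that $n_i-q_p^+(\tau)$ is the largest dimension of a subspace $W\subset W_i$ whose nonzero elements all satisfy $v_1>v_0$.

Take such a subspace, and set
\[
\psi=\sum_{l=0}^k\frac{(x_p-x)^l}{l!}\,y_l-y_p.
\]
On the graph of $f$, we have $\psi=f(x_p)-y_p+O((x-x_p)^{k+1})$. So multiplication by $\psi$ preserves $v_0$ and raises $v_1$ by more than $k$. The space $\psi W$ has the same dimension as $W$ and lies in $W(J+1,i)$. By \eqref{eq:sizes}, $\psi W\cap W_i$ has dimension at least $\dim W-2dMe$. Its nonzero elements satisfy $v_1-k>v_0$, which proves \eqref{eq:slow}.

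Now choose $\tau$ uniformly from $\{-k+1,\ldots,0\}^\pts$. The sum of $q_p^+-q_p^-$ over $k$ consecutive values of $\tau_p$ telescopes. Thus \eqref{eq:slow} gives, for every integer $u$,
\begin{equation}\label{eq:kappa}
\EE\sum_p(q_p^+-q_p^-)(\tau+u\one)\le\kappa,\qquad\text{where }\kappa=\frac{2dMem}{k}=\frac{em}{M^2}.
\end{equation}
Define
\[
\Phi(i,u)=\EE\,D_i(\tau+u\one),\qquad\Psi(i,u)=\Phi(i,u-1)-\Phi(i,u),\qquad\Delta_i=\Phi(i+1,0)-\Phi(i,0).
\]

\paragraph{Raising the orders of vanishing.}
Put $r=D+\eps m\le m$. Since $\tau\le0$, the monomials that span $W_i$ are global sections of $\WW_i(\tau)\otimes\OO((i+J)m)$. Comparing also with the degrees of the ambient line bundles, we obtain
\begin{equation}\label{eq:trivial}
-n_i(i+J)m\le\Phi(i,0)\le n_ikm,\qquad\Delta_J\ge-3Jem.
\end{equation}
For $u\ge k$, the same comparison gives $\Phi(i,u)\le-(u-k)rn_i$.

By \eqref{eq:qs} and \eqref{eq:kappa}, $\Psi(i,u+1)\le\Psi(i,u)+\kappa$. Therefore $\Phi(i,u)\ge\Phi(i,0)-u\Psi(i,0)-u^2\kappa$ for $u\ge1$. Taking $u=M^2J$ and using \eqref{eq:sizes}, we find
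\begin{equation}\label{eq:mass}
\Psi(i,0)\ge rn_i-\frac{n_im(k+i+J)}{M^2J}-Jem\ge(i-J)er-5Jem.
\end{equation}
We also have $\Psi(J,0)\le mn_J\le M_0Jem$, by \eqref{eq:qs}.

\paragraph{Multiplying by $y$.}
Let $J<i<MJ$. Multiplication by $y$ maps $W_i/W_{i-1}$ onto $W_{i+1}/W_i$. Both spaces have dimension $e$, so this map is an isomorphism. It coincides with multiplication by $y-y_p$, which sends $\WW_i(\tau-\ee_p)$ into $\WW_{i+1}(\tau)$ near $x_p$. At infinity, $y$ has a pole of order at most $D$ on each curve. So we get an injection of sheaves of rank $e$,
\[
\WW'/(\WW'\cap W_{i-1})\longrightarrow\big(\WW_{i+1}(\tau)/\WW_i(\tau)\big)\otimes\OO(D).
\]
Since $\WW'\cap W_{i-1}\subset\WW_{i-1}(\tau-\one)$, comparing degrees yields
\[
D_{i+1}(\tau)-D_i(\tau)+eD\ge D_i(\tau)+\sum_pq_p^-(\tau)-D_{i-1}(\tau-\one).
\]
Take expectations and apply \eqref{eq:qs} and \eqref{eq:kappa}. This gives
\[
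\Delta_i\ge\Delta_{i-1}+\Psi(i,0)-\Psi(i-1,0)-eD-\kappa.
\]
We telescope this inequality and insert \eqref{eq:trivial} and \eqref{eq:mass}. For $J\le i<MJ$ we obtain
\[
\Delta_i\ge(i-J)e(r-D)-(M_0+9)Jem=em\big(\eps(i-J)-(M_0+9)J\big).
\]
By \eqref{eq:trivial} and \eqref{eq:sizes}, the sum of these $\Delta_i$ is $\Phi(MJ,0)-\Phi(J,0)\le(2M+2M_0)J^2em$. Hence
\[
\eps\binom{(M-1)J}{2}\le\big((M_0+11)M+2M_0\big)J^2.
\]
This is false when $M$ is large in terms of $\eps$ and $\eta$.
\end{proof}

\paragraph{Counting poles.}
Take $\eta$ small in terms of $d$ and $\eps$, and apply Lemma \ref{le:relation}. Delete the curves on which $g$ vanishes. Apply Proposition \ref{pr:key} with $k=k_0+N$, where $N=s/\eta$. Let $S$ be a resolution of one of the resulting surfaces. It contains a lifted curve, so $g\neq0$ on $S$. We claim that
\begin{equation}\label{eq:poles}
H\cdot U\le2\eta\,H\cdot T.
\end{equation}

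Let $\Sigma$ be a general fiber of $x\colon S\to\PP^1$. Fix a point $z\in\Sigma$, with valuation $v$, and let $n_z$ be the multiplicity of $T|_\Sigma$ at $z$. Thus $v(y_i)\ge-n_z$ for all $i\le k$. For a polynomial $G$ of order at most $k_0$, put
\[
\widehat G=\sum_{i=0}^N(\partial^iG)\,\zeta^i/i!,
\]
regarded as a polynomial in $\zeta$ whose coefficients are functions on $\Sigma$. Extend $v$ to a valuation on such polynomials by $v(\sum b_i\zeta^i)=\min_i(v(b_i)+i\eta n_z)$.

The first $N$ derivatives of $y^sg-g_1$ vanish on $V_k$. By the Leibniz rule, $\widehat y^{\,s}\widehat g-\widehat g_1$ is divisible by $\zeta^{N+1}$. The derivation $\partial$ does not raise the degree in the fiber variables, so the coefficients of this difference have valuation at least $-(1+\eta)sn_z$. Hence the difference has valuation at least $-\eta sn_z$, and so does $\widehat g_1$. It follows that
\[
s\,v(\widehat y)+v(g)\ge s\,v(\widehat y)+v(\widehat g)\ge-\eta sn_z.
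\]
Consequently $-v(y)$ and $-v(y_1)$ are at most $2\eta n_z+v(g)/s$. This number is nonnegative, so it bounds the multiplicity of $U|_\Sigma$ at $z$. Summing over $z$, and using $\sum_zv(g)=0$, proves \eqref{eq:poles}.

In case (A) we have $a=m$, $H^2=0$, and $\deg(S/\CC^2)\le H\cdot U$. So $\Lambda(S)\le4\eta\,aH\cdot T\le4\eta A^2$ on $S$. By \eqref{eq:upper},
\[
\sum_i\Lambda(S_i)\le4\eta(2j)^{d-1}\delta.
\]
This contradicts \eqref{eq:lower} when $\eta<c/4$, and Theorem \ref{th:graphs} follows.\qed

\section{Proof of Theorem \ref{th:curves}}\label{sec:curves}
Again we recall the statement.
\begin{curvesAgain}
For every $\eps>0$ there is a number $C_\eps$ such that every set $\pts\subset\CC^2$ of $m$ points and every finite set $\curves$ of irreducible algebraic curves satisfy
\[
I(\pts,\curves)\le\eps\sqrt m\sum_{\gamma\in\curves}\deg\gamma+C_\eps\Big(m+\sum_{\gamma\in\curves}(\deg\gamma)^2\Big).
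\]
\end{curvesAgain}

We first show that there is no bad sequence of type (B). Suppose that there is one. Let $\alpha$ and $q$ be the degrees of $Q$ in the base variables and in the fiber variables, respectively.

\paragraph{The case $\lim\alpha/a>0$.}
Apply Proposition \ref{pr:key} with $k=d$. Then $\overline V$ is a hypersurface of class $\alpha H+qT$ in $\PP^2\times\PP^d$, so
\[
\delta\ge\alpha a\lambda^d,\qquad a^2H^2\cdot A^{d-1}\cdot\overline V=qa^2\lambda^{d-1}.
\]
On each surface $S_i$ we have $\deg(S_i/\CC^2)=H^2$ and $U\le H+T$. Hence $\Lambda(S_i)\le3a^2H^2+A^2/\lambda$. By \eqref{eq:upper},
\[
\sum_i\Lambda(S_i)\le\frac{3qa/\alpha+1}{\lambda}\,(2j)^{d-1}\delta.
\]
Since $qa/\alpha=O(1)$, this contradicts \eqref{eq:lower} for a large constant $\lambda$.

\paragraph{The case $\alpha=o(a)$.}
Here we adapt Lewko's interpolation argument for lines \cite{Lewko}. The function $\sigma|_\gamma$ is nonzero and has $o(w(\gamma))$ zeros. So each $\gamma$ has at least $\eps w(\gamma)/2$ regular points in $\pts$ at which $\sigma\ne0$. Let $\partial'=\partial_x+\sum_{i<d}y_{i+1}\partial_{y_i}$ and
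\[
\xi=\sigma\partial'-(\partial'Q)\,\partial_{y_d}.
\]
Along each curve, $\xi$ acts as $\sigma\,d/dx$.

Take a large constant $\mu$. Let $G$ be a polynomial of order less than $d$, with degree at most $\eps\mu a/4$ in $x,y$ and degree at most $\mu$ in the fiber variables. It has $\Omega(m\mu^{d+1})$ coefficients. For each $p\in\pts$ with $Q(p,\cdot)\not\equiv0$, and each $0\le i<\mu$, we ask that $(\xi^iG)(p,\cdot)$ be divisible by $Q(p,\cdot)$. The former is a polynomial of degree $O(\mu)$ in $d$ variables, so this imposes $O(\mu^{d-1})$ linear conditions. The total number of conditions is $O(m\mu^d)$. The implicit constants do not depend on $\mu$, so there is a nonzero solution $G$.

If $Q(p,\cdot)\equiv0$, then also $\sigma(p,\cdot)\equiv0$. Therefore $G|_\gamma$ vanishes to order $\mu$ at every regular point of $\gamma$ in $\pts$ at which $\sigma\neq0$. It thus has at least $\eps\mu w(\gamma)/2$ zeros and at most $(\eps\mu/4+o(1))w(\gamma)$ poles. So $G$ vanishes on every curve, contradicting the minimality of $d$.

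\paragraph{Counting incidences.}
A linear change of coordinates removes vertical lines from any finite family. Since there is no bad sequence, there is a number $K=K(\eps)$ with the following property. In any configuration, the curves $\gamma$ that have degree at most $\sqrt m/K$ and contain at least $\eps\sqrt m\deg\gamma$ points have total degree at most $K\sqrt m$. By \eqref{eq:bezout}, these curves have at most $(K+1)m$ incidences. A curve of degree greater than $\sqrt m/K$ has at most $m\le K^2(\deg\gamma)^2$ incidences. Every other curve has fewer than $\eps\sqrt m\deg\gamma$. Adding these three bounds proves Theorem \ref{th:curves}.\qed

\end{document}
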